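# A height gap for sums of radicals, with applications to Rémond's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a sum of integral $n$-th roots, over any algebraic field containing the $n$-th roots of unity, is either a multiple of one of its terms or has Weil height at least $(\log 2)/6$. The bound is independent of the field, of $n$, and of the number of terms. We deduce the lower bound predicted by Rémond's generalized Lehmer conjecture for all simple radical extensions, uniformly in the degree, and for the ring generated by any division group of finite rank. We also prove a conjecture of Plessis. For example, every nonzero element of $\mathbb Q(2^{1/2},2^{1/3},2^{1/4},\dots)$ other than $\pm2^x$, $x\in\mathbb Q$, has height at least $1/10$.

## 1. Introduction

A *radical* over a field $K$ is an element with a positive power in $K^\times$. The theorems of Kneser [K] and Schinzel [Sch], Lenstra's theory of entanglement [L], and the recent work of Chan, Pajaziti, Perissinotto and Perucca [CPPP] show that radicals satisfy very few additive relations. In particular, a sum of radicals is rarely a radical.

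Over number fields there is a stronger, quantitative question: can a sum of radicals be *close* to a radical? Let $h$ be the absolute logarithmic Weil height and $\mu$ the group of all roots of unity. Then $h(\alpha/\gamma)$ is a distance on $\overline{\mathbb Q}^\times/\mu$, and Rémond conjectured that the answer is no.

Throughout, $K$ is a number field and $\Gamma\subset K^\times$ is a finitely generated group. Put
$$\Gamma_{\rm div}=\{x\in\overline{\mathbb Q}^\times: x^n\in\Gamma\text{ for some }n\ge1\}.$$
For a set $S$ of primes, define $\Gamma_S$ in the same way, allowing only those $n$ whose prime factors lie in $S$.

**Conjecture** (Rémond [R, Conjecture 3.4], degree one form). *There is $c>0$ such that $h(\alpha)\ge c$ for all $\alpha\in K(\Gamma_{\rm div})^\times\setminus\Gamma_{\rm div}$.*

### Previous results

For $\Gamma$ of rank zero the conjecture is a theorem of Amoroso–Dvornicich [AD] and Amoroso–Zannier [AZ]. It is open for every $\Gamma$ of positive rank. The best partial results I know are the following.

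* Amoroso [A] and Plessis [P1] treated fields $K(\Gamma_{\{p\}})$ with $\Gamma$ cyclic, under conditions on the prime $p$.
* Conti, Del Corso, Plessis and Terracini [CDPT] treated $K(\mu,\Gamma_S)$ for a **finite** set $S$. They assume that, for all but at most one $p\in S$, the group $\Gamma$ consists of units at some place above $p$.
* Plessis [P2, §1.2] conjectured the bound for $K(\mu)$-linear combinations of a bounded number of elements of $\Gamma_{\rm div}$. He proved it when all conjugates of all elements of $\Gamma$ lie on the unit circle.

The first two results use ramification at fixed primes, and their constants depend on these primes. General Lehmer-type estimates such as [D] give bounds that tend to $0$ as the order of the radicals grows. None of these results gives a bound for $\mathbb Q(2^{1/p})$ that is uniform in the prime $p$.

### New results

Put $\kappa=(\log 2)/6=0.1155\ldots$

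**Theorem 1.** *Let $F\subset\overline{\mathbb Q}$ be any field containing the $n$-th roots of unity. Let $\gamma_1,\dots,\gamma_m$ satisfy $\gamma_i^n\in F^\times$, and suppose that they are integral at all places dividing $n$. Put $\alpha=\gamma_1+\dots+\gamma_m$. Then either $\alpha\in F\gamma_i$ for some $i$, or $h(\alpha)\ge\kappa$.*

The constant is within a factor $3$ of the best possible, because $h(1+2^{1/n})\to0.3230\ldots$ The integrality hypothesis cannot be dropped. Indeed, $\theta=\big(\frac{2+i}{2-i}\big)^{1/j}$ has height tending to $0$, and $\theta=\operatorname{Re}\theta+i\operatorname{Im}\theta$ is a sum of two square roots over $\mathbb Q(\operatorname{Re}\theta)$.

**Corollary 2.** *Let $\alpha$ be a finite sum of radicals of rational integers, of any orders and with any choice of branches. Then either some positive power of $\alpha$ is rational, or $h(\alpha)\ge(\log5)/24$. The same holds for radicals of algebraic integers of $K$, with "rational" replaced by "in $K$" and with a constant depending only on $[K:\mathbb Q]$.*

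**Theorem 3.** *Let $S$ be a finite set of primes and $\ell\ge1$. There is $c=c(K,\Gamma,S,\ell)>0$ such that $h(\alpha)\ge c$ for every nonzero $\alpha\notin\Gamma_{\rm div}$ of any of the following three kinds.*

*(a) $\alpha\in K(\Gamma_S,\gamma)$ for some $\gamma\in\Gamma_{\rm div}$.*

*(b) $\alpha=\frac1d\sum_i c_i\gamma_i$, with any finite number of terms. Here $d,n$ are positive integers, the $c_i$ are algebraic integers of $K(\mu)$, $\gamma_i^n\in\Gamma$, and all prime factors of $\gcd(n,d)$ lie in $S$.*

*(c) $\alpha=\sum_{i=1}^{\ell}c_i\gamma_i$ with $c_i\in K(\mu)$ and $\gamma_i\in\Gamma_{\rm div}$.*

Part (a) is uniform in $\gamma$. It therefore proves Rémond's bound for the field $K(a^{1/2},a^{1/3},a^{1/4},\dots)$, for every $a\in K^\times$ and every compatible choice of roots.

Part (b) with $d=1$ proves the bound on the whole ring $\mathcal O_K[\Gamma_{\rm div}]$, in any rank and with all roots of unity. Every element of $K(\Gamma_{\rm div})$ can be written as $\frac1d\sum c_i\gamma_i$ for some $n$ and $d$. The constant in [CDPT] depends on the primes dividing $n$, whereas ours depends only on those dividing $\gcd(n,d)$. In particular (b) covers $K(\mu,\Gamma_S)$ without the unit hypothesis of [CDPT].

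Part (c) proves Plessis's conjecture for every $\Gamma$.

In the basic example the constant can be made explicit.

**Theorem 4.** *Every nonzero element of the real field $\mathbb Q(2^{1/2},2^{1/3},2^{1/4},\dots)$ that is not of the form $\pm2^x$, $x\in\mathbb Q$, has height at least $1/10$.*

I do not prove the full conjecture. For example, a bound for all of $\mathbb Q(\zeta_p,2^{1/p})$ that is uniform in $p$ remains open.

### Method

We study the matrix of multiplication by $\alpha$ in a basis of radicals, normalized to be a basis of characters. The Fourier transform on a group of order $N$ preserves norms, up to scaling, at every place not dividing $N$. So this matrix has height $Nh(\alpha)$, up to a defect at the places dividing $N$.

A subspace of small height is close to a coordinate subspace. This forces a certain commutator to have rank less than $N$. But that commutator is an invertible matrix times multiplication by an element of a field, so it must vanish.

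This argument (§§3–4) handles all large primes with one constant. The finitely many remaining primes are treated by ramification theory (§5).

## 2. Notation and quoted results

We regard $\overline{\mathbb Q}$ as a subfield of $\mathbb C$ and put $\zeta_n=e^{2\pi i/n}$. For a place $v$ of a number field $k$, the absolute value $|\cdot|_v$ extends a standard one on $\mathbb Q$, and $d_v=[k_v:\mathbb Q_v]/[k:\mathbb Q]$. Thus $h(x)=\sum_vd_v\log^+|x|_v$. Sums of this type do not change when $k$ is enlarged. We often use the inequality $h(g\alpha/\alpha)\le2h(\alpha)$ for a Galois automorphism $g$.

We use four known theorems.

**(AZ)** [AD], [AZ]. There is $b(K)>0$, depending only on $[K:\mathbb Q]$, such that $h(x)\ge b(K)$ for all $x\in K(\mu)^\times\setminus\mu$. One may take $b(\mathbb Q)=(\log5)/12$.

**(Sch)** [Sch, Theorem 2]. If $a\in K^\times$ and $K(\zeta_n,a^{1/n})/K$ is abelian, then $a^m\in K^{\times n}$ for some $m\mid n$ with $\zeta_m\in K$. Hence a radical $x$ over $K$ that lies in $K(\mu)$ satisfies $x^w\in\mu K^\times$, where $w=|\mu\cap K|$.

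**(Kum)** (See [PS, Theorem 3.1].) If $a_1,\dots,a_r\in K^\times$ are multiplicatively independent, then $n^r/[K(\mu,a_1^{1/n},\dots,a_r^{1/n}):K(\mu)]$ is bounded independently of $n$.

**(Sen)** ([Sen]; see also [T, §4].) Let $\mathcal K$ be a complete discretely valued field of characteristic $0$, with algebraically closed residue field of characteristic $p$ and absolute ramification index $e$. Let an infinite closed subgroup $G\subset{\rm GL}_m(\mathbb Z_p)$ be the Galois group of an extension of $\mathcal K$. Put $G(n)=\{g\in G:g\equiv1\bmod p^n\}$. Then there is $c_0\ge 0$ such that the upper ramification groups satisfy
$$G^{ne+c_0}\subset G(n)\subset G^{ne-c_0}\qquad\text{for all large }n.$$

## 3. The height gap

Give $k_v^N$ and its exterior powers the Euclidean norm if $v$ is archimedean, and the maximum norm otherwise. The height of a subspace $W\subset k^N$ with basis $w_1,\dots,w_m$ is
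$$h(W)=\sum_vd_v\log\|w_1\wedge\dots\wedge w_m\|_v.$$
For an $N\times N$ matrix $M$ put
$$h_v(M)=\log\max_{0\le j\le N}\|\wedge^jM\|_v,\qquad h(M)=\sum_vd_vh_v(M).$$
Here the norms are operator norms and $\wedge^0M=1$. The following facts are immediate.

* $h_v(MM')\le h_v(M)+h_v(M')$, and $h_v$ is unchanged by multiplication by isometries.
* $h_v({\rm diag}(x_1,\dots,x_N))=\sum_i\log^+|x_i|_v$.
* For finite $v$, $h_v(M)$ is the maximum of $\log^+|\xi|_v$ over the minors $\xi$ of $M$.
* If $M$ is invertible and $k^I\subset k^N$ is a coordinate subspace, then $h(Mk^I)\le h(M)$.

**Lemma 3.1.** *For every subspace $W\subset k^N$ and every diagonal matrix $D$,*
$$\dim(W+DW)-\dim W\le\frac{2\,h(W)}{\log2}.$$

*Proof.* Let $m=\dim W$, and let $s$ be the left side. Choose a basis $w_1,\dots,w_m$ of $W$ such that $w_1,\dots,w_m,Dw_1,\dots,Dw_s$ are independent. Apply Laplace expansion to a nonzero maximal minor of these $m+s$ columns. We obtain disjoint sets of coordinates $J,J'$ such that the $J$-minor of $(w_1,\dots,w_m)$ and the $J'$-minor of $(Dw_1,\dots,Dw_s)$ are nonzero. As $D$ is diagonal, the $J'$-minor of $(w_1,\dots,w_s)$ is nonzero too.

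Hence $W$ is the graph of a linear map $X:k^J\to k^{J^c}$ of rank $t\ge s$. Let $\xi$ be a nonzero $t\times t$ minor of $X$, with $\xi=1$ if $t=0$. Let $\omega$ be the exterior product of the columns of $\binom{1}{X}$.

At a finite place, $\|\omega\|_v^2\ge\max(1,|\xi|_v)^2\ge|\xi|_v$. At an archimedean place, let $\lambda_1,\dots,\lambda_t$ be the nonzero singular values of $X$. Then
$$\|\omega\|_v^2=\det(1+X^*X)=\prod_i(1+\lambda_i^2)\ge2^t\prod_i\lambda_i\ge2^t|\xi|_v.$$
The product formula for $\xi$ gives $2h(W)\ge t\log2$. ∎

**Lemma 3.2.** *Let $Y$ be an $N\times N$ matrix over $k$. Suppose that the block $Y_{I,I^c}$ has rank at most $\rho$ for every set $I$ of indices. Then $\operatorname{rank}(DY-YD)\le3\rho$ for every diagonal $D$.*

*Proof.* For $D={\rm diag}(x_1,\dots,x_N)$ the commutator has entries $(x_i-x_j)Y_{ij}$. The variable $x_i$ occurs only in row $i$ and column $i$, so every minor has degree at most $2$ in each variable. A nonzero polynomial of this kind does not vanish on all of $\{0,1,2\}^N$. We may therefore assume that $x\in\{0,1,2\}^N$.

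For $c\in\{0,1,2\}$, let $I=\{i:x_i=c\}$. The rows of the commutator indexed by $I$ are obtained from $Y_{I,I^c}$ by rescaling columns and adding zero columns. So each of the three groups of rows has rank at most $\rho$. ∎

Now let $F\subset F'\subset\overline{\mathbb Q}$, where $F'/F$ is a finite Kummer extension. Thus its group $G$ is abelian, and all characters $\chi\in\widehat G$ take values in $F$. Put $N=|G|$. Each $\alpha\in F'$ decomposes uniquely as
$$\alpha=\sum_{\chi\in\widehat G}\alpha_\chi,\qquad\sigma\alpha_\chi=\chi(\sigma)\alpha_\chi\quad(\sigma\in G).$$
Define the matrix $M_\alpha=(\alpha_{\chi\psi^{-1}})_{\chi,\psi\in\widehat G}$ and the *defect*
$$\delta(\alpha)=\frac1N\sum_{v\mid N}d_v\Big(h_v(M_\alpha)-\sum_{\sigma\in G}\log^+|\sigma\alpha|_v\Big).$$
The sum is over the finite places dividing $N$ of any number field $k$ containing $\zeta_N$ and all the $\sigma\alpha$. At every finite place,
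$$h_v(M_\alpha)\le N\log^+\max_\chi|\alpha_\chi|_v.\tag{1}$$

**Proposition 3.3.** *If $\alpha\in F'^\times$ and $h(\alpha)+\delta(\alpha)<\kappa$, then $\alpha=\alpha_\chi$ for some $\chi$. In particular $\sigma\alpha/\alpha\in\mu$ for all $\sigma\in G$.*

*Proof.* Consider the space of functions $G\to\overline{\mathbb Q}$, with the basis $\widehat G$. For $x\in F'$, the matrix $M_x$ represents multiplication by the function $\sigma\mapsto\sigma x=\sum_\chi x_\chi\chi(\sigma)$. Hence $x\mapsto M_x$ is a ring homomorphism, and $M_x$ is invertible whenever $x\ne0$. For $\tau\in G$, the diagonal matrix $D_\tau={\rm diag}(\chi(\tau))_\chi$ satisfies
$$D_\tau M_xD_\tau^{-1}=M_{\tau x}.$$

The character table of $G$ conjugates $M_\alpha$ to ${\rm diag}(\sigma\alpha)_{\sigma\in G}$. At an archimedean place this table is $\sqrt N$ times a unitary matrix. At a finite place not dividing $N$, both the table and its inverse are integral. At all these places $h_v(M_\alpha)=\sum_\sigma\log^+|\sigma\alpha|_v$. Therefore
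$$h(M_\alpha)=N\big(h(\alpha)+\delta(\alpha)\big),\qquad\text{so}\qquad\rho:=\frac{2h(M_\alpha)}{\log2}<\frac N3.$$

Fix $\tau\in G$ and put $\beta=\tau\alpha/\alpha$. For $I\subset\widehat G$, apply Lemma 3.1 to $W=M_\alpha k^I$ and $D_\tau$. Since $D_\tau W=M_{\tau\alpha}k^I=M_\alpha M_\beta k^I$, we obtain
$$\dim(k^I+M_\beta k^I)-|I|\le\rho.$$
The left side is the rank of $(M_\beta)_{I^c,I}$, and $I$ is arbitrary. By Lemma 3.2, for every $\sigma\in G$ the matrix
$$D_\sigma M_\beta-M_\beta D_\sigma=M_{\sigma\beta-\beta}D_\sigma$$
has rank at most $3\rho<N$. This forces $\sigma\beta-\beta=0$.

Thus $\tau\alpha/\alpha\in F$ for every $\tau$. So $\alpha$ is a common eigenvector of $G$, which is the assertion. ∎

**Proof of Theorem 1.** Assume that $\alpha\ne0$ and $h(\alpha)<\kappa$. Take $F'=F(\gamma_1,\dots,\gamma_m)$. Every prime factor of $N$ divides $n$. Each $\alpha_\chi$ is the sum of those $\gamma_i$ on which $G$ acts by $\chi$, so it is integral at all $v\mid N$. By (1), $\delta(\alpha)\le0$.

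Proposition 3.3 gives $\alpha=\alpha_\chi$ for some $\chi$. Some $\gamma_i$ has this character, and then $\alpha/\gamma_i\in F$. ∎

**Proof of Corollary 2.** Suppose that $\alpha\ne0$ and $h(\alpha)<\min(\kappa,b(K)/2)$. Theorem 1 with $F=K(\mu)$ gives $\alpha=x\gamma$, where $x\in K(\mu)$ and $\gamma$ is a radical over $K$.

For $g\in{\rm Gal}(\overline{\mathbb Q}/K)$, the quotient $g\alpha/\alpha$ lies in $K(\mu)$ and has height less than $b(K)$. By (AZ) it is a root of unity. There are only finitely many such quotients, so some positive power of $\alpha$ lies in $K$. ∎

## 4. Two bounds for the defect

### Simple radical extensions

Let $p$ be an odd prime and $E$ a number field unramified above $p$. Let $a\in E$ be a unit at all places above $p$, and let $\gamma^q=a$ with $q=p^\nu$. Put $E'=E(\gamma)$. For a number field $B$ write $\mathcal O_{B,p}=\mathcal O_B\otimes\mathbb Z_p$, and define
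$$\iota=\frac{\log\,[\mathcal O_{E',p}:\mathcal O_{E,p}[\gamma]]}{[E':\mathbb Q]}.$$

**Lemma 4.1.** *We have $\iota\le\frac{\log p}{p-1}$. If $a$ is not a $p$-th power in any completion of $E$ above $p$, then $\iota=0$.*

*Proof.* Fix a place $w\mid p$ of $E$. Let $\mathcal O$ be the ring of integers of $E_w$; it has uniformizer $p$. Let $s\le\nu$ be maximal such that $a=b^{p^s}$ for some $b\in\mathcal O^\times$, and put $m=p^{\nu-s}$. Then $X^q-a=f_0f_1\cdots f_s$, where
$$f_0=X^m-b,\qquad f_j=\frac{X^{mp^j}-b^{p^j}}{X^{mp^{j-1}}-b^{p^{j-1}}}\quad(1\le j\le s).$$

Let $\omega$ be the Teichmüller unit with $\omega^m\equiv b\pmod p$. Modulo $p$, each $f_j$ is a power of $X-\omega$. We compute the valuation of $f_j(\omega)$.

* For $j\ge1$, $f_j(\omega)$ is a unit times $1+u+\dots+u^{p-1}$ with $u\equiv1\pmod p$. As $p$ is odd, this has valuation $1$.
* If $m>1$, then $b$ is not a $p$-th power. Since $1+p^2\mathcal O=(1+p\mathcal O)^p$, the element $f_0(\omega)=\omega^m-b$ has valuation $1$.

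So each $f_j(X+\omega)$ is linear or Eisenstein. Hence $f_j$ is irreducible and $\mathcal O[X]/(f_j)$ is a maximal order.

The minimal polynomial $f$ of $\gamma$ over $E$ is therefore $\prod_{j\in J}f_j$ for some $J$, and the normalization of $\mathcal O[X]/(f)$ is $\prod_{j\in J}\mathcal O[X]/(f_j)$. For monic $g,g'$ coprime over $E_w$, the injection
$$\mathcal O[X]/(gg')\longrightarrow\mathcal O[X]/(g)\times\mathcal O[X]/(g')$$
has cokernel $\mathcal O[X]/(g,g')$. Split off the factors $f_j$ in decreasing order of $j$. For $j\ge1$, the cokernel that arises is a quotient of
$$\mathcal O[X]/(f_j,\,f_0\cdots f_{j-1})=\mathcal O[X]/(p,\,f_0\cdots f_{j-1}).$$
This module has length $mp^{j-1}=\deg f_j/(p-1)$. The total length is thus at most $\deg f/(p-1)$, and it is $0$ if $s=0$.

Each unit of length contributes $[E_w:\mathbb Q_p]\log p$ to the logarithm of the index. Summing over $w$ proves the lemma. ∎

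**Lemma 4.2.** *Let $F=E(\mu)$ and $F'=F(\gamma)$. Every $\alpha\in E'^\times$ has $\delta(\alpha)\le\iota$. Consequently, if $h(\alpha)<\kappa-\iota$, then $g\alpha/\alpha\in\mu$ for all $g\in{\rm Gal}(\overline{\mathbb Q}/E(\mu))$.*

*Proof.* The group $G$ is cyclic of order $N\mid q$. We have $\gamma^N\in F$, and $\chi(\sigma)=\sigma\gamma/\gamma$ generates $\widehat G$. Put $B=E(\gamma^N)\subset F$. Then $1,\gamma,\dots,\gamma^{N-1}$ is a $B$-basis of $E'$, and the elements of $G$ restrict to the $N$ embeddings of $E'$ over $B$.

Write $\alpha\gamma^j=\sum_iA_{ij}\gamma^i$ with $A_{ij}\in B$. Comparing components gives $M_\alpha=(\gamma^{i-j}A_{ij})$, with rows and columns indexed by $\chi^i,\chi^j$. As $\gamma$ is a unit above $p$, we have $h_v(M_\alpha)=h_v(A)$ for $v\mid p$.

Let $v\mid p$ lie over the place $w$ of $B$. Write $E'\otimes_BB_w=\prod_{u\mid w}E'_u$, and choose an $\mathcal O_w$-basis of each ring of integers $\mathcal O_u$. In the resulting basis, multiplication by $\alpha$ has a block diagonal matrix $A'$. Each block is integral or has integral inverse. The Smith normal form then gives
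$$h_w(A')=\sum_{u\mid w}[E'_u:B_w]\log^+|\alpha|_u=\sum_{\sigma\in G}\log^+|\sigma\alpha|_v.$$

We have $A=R^{-1}A'R$, where the integral matrix $R$ expresses the $\gamma^i$ in the new basis. Here $h_w(R)=0$, and
$$h_w(R^{-1})=-\log|\det R|_w=\frac{\log\,[\prod_u\mathcal O_u:\mathcal O_w[\gamma]]}{[B_w:\mathbb Q_p]}.$$
Summing over $w\mid p$ with the weights $d_w$ yields
$$\delta(\alpha)\le\frac{\log\,[\mathcal O_{E',p}:\mathcal O_{B,p}[\gamma]]}{N[B:\mathbb Q]}\le\iota.$$
The last assertion follows from Proposition 3.3. ∎

### Short sums

**Lemma 4.3.** *In the setting of Proposition 3.3, suppose that $G$ is a $p$-group and that at most $\ell$ of the $\alpha_\chi$ are nonzero. Then*
$$\delta(\alpha)\le\frac{\ell\log p}{p-1}+\ell\,2^\ell h(\alpha).$$

*Proof.* Fix $\chi$ with $\alpha_\chi\ne0$. For each other $\psi$ with $\alpha_\psi\ne0$, choose $\tau_\psi\in G$ such that $\psi(\tau_\psi)\ne\chi(\tau_\psi)$. Then
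$$\Big(\prod_\psi\big(\tau_\psi-\psi(\tau_\psi)\big)\Big)\alpha=\alpha_\chi\prod_\psi\big(\chi(\tau_\psi)-\psi(\tau_\psi)\big).$$
The left side is a combination of at most $2^\ell$ conjugates of $\alpha$, with algebraic integer coefficients. At $v\mid p$, the difference of two distinct $p$-power roots of unity has absolute value at least $p^{-1/(p-1)}$.

So there is a set $\Sigma\subset G$ with $|\Sigma|\le\ell2^\ell$ such that, for all $v\mid p$,
$$\max_\chi|\alpha_\chi|_v\le p^{\ell/(p-1)}\max_{\tau\in\Sigma}|\tau\alpha|_v.$$
Now apply (1). ∎

## 5. Removing finitely many primes

Let $a_1,\dots,a_r$ be a basis of $\Gamma$ modulo torsion. Fix logarithms and put $a_i^x=\exp(x\log a_i)$ for $x\in\mathbb Q$. Let $L=K(\Gamma_{\rm div})$ and $\mathcal G={\rm Gal}(L/K)$.

Embed $\mathcal G$ in $\mathcal A=\widehat{\mathbb Z}^r\rtimes\widehat{\mathbb Z}^\times$ by writing $g=(b,u)$ when
$$g\zeta_n=\zeta_n^u,\qquad ga_i^{1/n}=\zeta_n^{b_i}a_i^{1/n}\qquad\text{for all }n.$$
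By (Kum), the group $T={\rm Gal}(L/K(\mu))$ is open in $\widehat{\mathbb Z}^r$. The cyclotomic character also has open image, so $\mathcal G$ is open in $\mathcal A$.

Write $T=\prod_pT_p$ with $T_p\subset\mathbb Z_p^r$. The pro-$p$ group $T_p$ fixes every $x$ such that $x^n\in\Gamma$ for some $n$ prime to $p$. For $\alpha\in L^\times$ put
$$\mathcal G_\alpha=\{g\in\mathcal G:g\alpha/\alpha\in\mu\}.$$
This is an open, hence closed, subgroup of $\mathcal G$. It does not change when $\alpha$ is multiplied by an element of $\Gamma_{\rm div}$.

**Proposition 5.1.** *For every finite set $S$ of primes there is $c>0$ with the following property. If $\alpha\in L^\times$, $h(\alpha)<c$, and $T_p\subset\mathcal G_\alpha$ for all $p\notin S$, then $\alpha\in\Gamma_{\rm div}$.*

The proof uses two lemmas. The first adapts known methods: the descent of [A], the powering argument of [ADZ], and the use of Sen's theorem by Conti, Piras and Terracini (see [T] and [CDPT]). We need it on all of $L$, where infinite tame ramification may occur, so we give a full proof.

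**Lemma 5.2.** *For every prime $p$ there are an integer $n_0$ and $c_p>0$ such that $p^{n_0}\mathbb Z_p^r\subset\mathcal G_\alpha$ whenever $\alpha\in L^\times$ and $h(\alpha)<c_p$.*

*Proof.* Let $\mathcal A_p=\mathbb Z_p^r\rtimes\mathbb Z_p^\times$, a direct factor of $\mathcal A$. For $n\ge1$ put
$$U_n=\{(b,u)\in\mathcal A_p:\ b\equiv0,\ u\equiv1\bmod p^n\}.$$
These groups are normal in $\mathcal A$. Choose $m\ge2$ with $U_m\subset\mathcal G$. For $n\ge m$, let $L_n$ be the fixed field of $U_n$. It is generated over $K$ by $\zeta_{p^n}$, the $a_i^{1/p^n}$, and all $\zeta_j$ and $a_i^{1/j}$ with $p\nmid j$. We have $L=\bigcup_nL_n$.

Fix an embedding $\overline{\mathbb Q}\subset\mathbb C_p$. Let $\mathcal K$ be the completed maximal unramified extension of the closure of $K$. Let $P\subset\mathcal G$ be the wild inertia group. Roots of order prime to $p$ generate tame extensions, so $P\subset\mathcal A_p$.

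*Step 1. There is an integer $t$ such that, for every large $n$, some $\sigma_n\in P\cap U_{n-t}$ has the following property: the closed group generated by its $\mathcal G$-conjugates contains $U_{n-1}$.*

The $p$-adic cyclotomic character has infinite image on $P$. So there is $\tau=(b,u)\in P\cap U_m$ with $u\ne1$. Put $s={\rm ord}_p(u-1)\ge m$. Then
$$\tau^{p^j}=\Big(\frac{u^{p^j}-1}{u-1}\,b,\ u^{p^j}\Big)\in U_{j+m},\qquad{\rm ord}_p(u^{p^j}-1)=j+s.$$

Let $H$ be the closed group generated by the conjugates of $\tau^{p^j}$. The commutator of $\tau^{p^j}$ with a translation $x\in p^s\mathbb Z_p^r$ is the translation $(u^{p^j}-1)x$. Hence $H\supset p^{j+2s}\mathbb Z_p^r$. As $H$ contains $\tau^{p^{j+2s}}$, it also contains $(0,u^{p^{j+2s}})$. Thus $H\supset U_{j+3s}$. Take $t=3s+1$ and $\sigma_n=\tau^{p^{n-t}}$.

*Step 2. There is $\rho<1$ such that $|\sigma_nx/x-1|_p\le\rho$ for all large $n$ and all $x\in L_n^\times$.*

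Let $\mathcal K_n=\mathcal K(\zeta_{p^n},a_1^{1/p^n},\dots,a_r^{1/p^n})$, and let
$$G={\rm Gal}\Big(\bigcup_n\mathcal K_n\Big/\mathcal K\Big)\subset\mathcal A_p\subset{\rm GL}_{r+1}(\mathbb Z_p).$$
Apply (Sen); here $G(n)=G\cap U_n$. Put $y=(n-t)e-c_0$, and fix an integer $t'$ with $t'e\ge te+2c_0+1$. For large $n$ we have $y>1$ and
$$G(n-t)\subset G^y,\qquad G^{y-1}\subset G(n-t').$$

The element $x$ lies in $\mathcal K_n\mathcal K'$ for some finite tame Galois extension $\mathcal K'\subset L\mathcal K$ of $\mathcal K$. Let $H={\rm Gal}(\mathcal K_n\mathcal K'/\mathcal K)$. The kernel of $H\to G/G(n)$ has order prime to $p$, so this map is injective on wild inertia. The upper numbering is compatible with quotients [Se, Ch. IV]. Hence, for $z>0$, the group $H^z$ maps isomorphically onto the image of $G^z$.

Since $\sigma_n$ lies in wild inertia, it follows that its image in $H$ lies in $H^y$. It also follows that $|H^{y-1}|\le p^{(r+1)t'}$. In the lower numbering, $H^y=H_{\psi(y)}$, where
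$$\psi(y)=\int_0^y[H:H^z]\,dz\ge|H|\,p^{-(r+1)t'}.$$
Let ${\rm ord}$ be the normalized valuation of $\mathcal K_n\mathcal K'$. Then ${\rm ord}(\sigma_nx/x-1)\ge\psi(y)$, as one checks on units and on a uniformizer. Since ${\rm ord}(p)=e|H|$, we may take $\rho=p^{-1/(ep^{(r+1)t'})}$.

*Step 3. There are $c'>0$ and $n_1>m$ such that $U_{n-1}\subset\mathcal G_\alpha$ whenever $n\ge n_1$, $\alpha\in L_n^\times$ and $h(\alpha)<c'$.*

The conjugates of $\sigma_n$ in ${\rm Gal}(L_n/K)$ lie in $U_{n-t}/U_n$. So its centralizer has index at most $C=p^{(r+1)t}$. Put $\beta=\sigma_n\alpha/\alpha$. For $g$ in the centralizer we have $g\beta=\sigma_n(g\alpha)/g\alpha$, so $|g\beta-1|_p\le\rho$ by Step 2. This inequality therefore holds for a proportion at least $\theta=1/(C[K:\mathbb Q])$ of the conjugates of $\beta$ over $\mathbb Q$.

Choose a power $Q$ of $p$ such that $|z-1|_p\le\rho$ implies $|z^Q-1|_p\le4^{-1/\theta}$. If $\beta^Q\ne1$, then
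$$\log4\le h\big((\beta^Q-1)^{-1}\big)=h(\beta^Q-1)\le\log2+2Q\,h(\alpha).$$
So $h(\alpha)<c':=(\log2)/(2Q)$ implies $\sigma_n\in\mathcal G_\alpha$. Applying this to all $K$-conjugates of $\alpha$ shows that $\mathcal G_\alpha$ contains all conjugates of $\sigma_n$. Step 1 now gives the claim.

*Step 4. Descent.*

Let $n$ and $\alpha$ be as in Step 3. The map $g\mapsto g\alpha/\alpha$ is a character of $p^{n-1}\mathbb Z_p^r/p^n\mathbb Z_p^r$. So there is $\gamma=\prod_ia_i^{e_i/p^n}$, with $0\le e_i<p$, such that $\alpha'=\alpha/\gamma$ is fixed by $p^{n-1}\mathbb Z_p^r$.

Let $g=(0,1+p^{n-1})\in\mathcal A_p$, and write $g\alpha'=\xi\alpha'$ with $\xi\in\mu$. The element $g^p$ fixes $\alpha'$, and $g$ fixes all roots of unity of order prime to $p$. Hence $\xi$ has $p$-power order. Choose $\eta$ with $\eta^{p^{n-1}}=\xi$, so that $g\eta=\xi\eta$. Then
$$\alpha'/\eta\in L_{n-1},\qquad h(\alpha'/\eta)\le h(\alpha)+p^{1-n}\sum_ih(a_i).$$

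Choose $n_0\ge n_1$ with $\sum_{n>n_0}p^{1-n}\sum_ih(a_i)<c'/2$, and put $c_p=c'/2$. If $\alpha\in L^\times$ has $h(\alpha)<c_p$, we can repeat this step down to level $n_0$. Thus $\alpha\in\Gamma_{\rm div}L_{n_0}^\times$, which proves the lemma. ∎

The second lemma is due to Rémond (see [P2, §1.2]). We include a short proof.

**Lemma 5.3.** *For every finite extension $K_1/K$ there is $c>0$ such that every $\alpha\in\Gamma_{\rm div}K_1(\mu)^\times$ with $h(\alpha)<c$ lies in $\Gamma_{\rm div}$.*

*Proof.* Write $\alpha=\gamma x$ with $\gamma\in\Gamma_{\rm div}$ and $x\in K_1(\mu)$. Assume that $h(\alpha)<b(K_1)/2$. As in the proof of Corollary 2, $\alpha$ is a radical over $K_1$, and hence so is $x$. Put $w=|\mu\cap K_1|$. By (Sch),
$$\alpha^w=\zeta\,y\prod_ia_i^{x_i}\qquad\text{with }\zeta\in\mu,\ y\in K_1^\times,\ x_i\in\mathbb Q\cap[0,1).$$
The height of $y$ is bounded, so $y$ lies in a fixed finite set by Northcott's theorem.

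Suppose that $\alpha\notin\Gamma_{\rm div}$. Then $y,a_1,\dots,a_r$ are multiplicatively independent. The logarithmic embedding of a finitely generated subgroup of $K_1^\times$ has discrete image and finite kernel. So the logarithmic vectors of these elements are linearly independent over $\mathbb R$. Consequently
$$w\,h(\alpha)=\frac12\sum_vd_v\Big|\log|y|_v+\sum_ix_i\log|a_i|_v\Big|$$
is at least a positive constant depending only on $y$. Taking the minimum over the finitely many $y$ proves the lemma. ∎

**Proof of Proposition 5.1.** Suppose that $h(\alpha)<c_p$ for all $p\in S$. By Lemma 5.2, the closed group $\mathcal G_\alpha$ contains
$$T'=\prod_{p\notin S}T_p\times\prod_{p\in S}p^{n_0(p)}\mathbb Z_p^r.$$
This is an open subgroup of $T$ that does not depend on $\alpha$. Its fixed field is $K_1(\mu)$ for some finite extension $K_1/K$.

The map $g\mapsto g\alpha/\alpha$ is a continuous character of $T'$, and it extends to $\widehat{\mathbb Z}^r$. It therefore equals $g\mapsto g\gamma/\gamma$ for some $\gamma=\prod_ia_i^{x_i}$ with $x_i\in\mathbb Q$. Thus $\alpha/\gamma\in K_1(\mu)$, and Lemma 5.3 applies. ∎

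## 6. Proof of Theorem 3

Enlarging $S$ only strengthens the statement. We may therefore assume that every $p\notin S$ satisfies the following conditions:

* $p$ is odd and unramified in $K$;
* $\Gamma$ consists of units at all places above $p$;
* $\frac{\ell\log p}{p-1}\le\kappa/2$.

Let $\alpha\ne0$ be of one of the three kinds, with $(1+\ell2^\ell)h(\alpha)<\kappa/2$. By Proposition 5.1, it suffices to prove that $T_p\subset\mathcal G_\alpha$ for each $p\notin S$.

**(a)** Let $\gamma^n\in\Gamma$, and write $n=qn'$ with $q$ a power of $p$ and $p\nmid n'$. Then $K(\gamma)=K(\gamma^q,\gamma^{n'})$. So $\alpha\in E(\gamma^{n'})$, where $E$ is generated over $K$ by $\gamma^q$ and finitely many elements of $\Gamma_S$.

These generators of $E$ are roots, of order prime to $p$, of elements of $\Gamma$. Hence $E$ is unramified above $p$, and $T_p$ fixes $E(\mu)$. Moreover $(\gamma^{n'})^q\in\Gamma$ is a unit above $p$. Lemma 4.1 gives $\iota\le\kappa/2$, and Lemma 4.2 gives $T_p\subset\mathcal G_\alpha$.

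**(b)** If $p\nmid n$, then $T_p$ fixes $\alpha$. If $p\mid n$, then $p\nmid d$, so all the terms $c_i\gamma_i/d$ are integral above $p$. Let $q$ be the $p$-part of $n$, and let $F\supset K(\mu)$ be the fixed field of $T_p$. The $q$-th powers of the terms lie in $F$. Theorem 1, with $q$ in place of $n$, gives $\alpha\in F\gamma_i$ for some $i$. Hence $T_p\subset\mathcal G_\alpha$.

**(c)** Let $F$ be the fixed field of $T_p$, and let $F'=F(\gamma_1,\dots,\gamma_\ell)$. Then ${\rm Gal}(F'/F)$ is a finite quotient of $T_p$, and at most $\ell$ of the $\alpha_\chi$ are nonzero. Lemma 4.3 gives $h(\alpha)+\delta(\alpha)<\kappa$. Proposition 3.3 gives $T_p\subset\mathcal G_\alpha$. ∎

## 7. Proof of Theorem 4

Use the notation of §5 with $K=\mathbb Q$ and $\Gamma=\langle2\rangle$. Let $\alpha\in\mathbb Q(2^{1/n})^\times$ satisfy $h(\alpha)<1/10$. We first show that $T_p\subset\mathcal G_\alpha$ for every prime $p$.

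This is clear if $p\nmid n$. Otherwise write $n=qn'$ with $q$ a power of $p$ and $p\nmid n'$. Put $E=\mathbb Q(2^{1/n'})$ and $\gamma=2^{1/q}$. Then $\alpha\in E(\gamma)$, and $T_p$ fixes $E(\mu)$.

*The case $p\ge1093$.* Lemma 4.1 gives $\iota\le(\log1093)/1092<0.01$. So $h(\alpha)<\kappa-\iota$, and Lemma 4.2 applies.

*The case $2<p<1093$.* The least Wieferich prime is $1093$, so $2^{p-1}\not\equiv1\pmod{p^2}$. In an unramified extension of $\mathbb Q_p$, a unit that is a $p$-th power is congruent modulo $p^2$ to its Teichmüller representative. Hence $2$ is not a $p$-th power in such a field. So $\iota=0$, and Lemma 4.2 applies.

*The case $p=2$.* Let $F=E(\mu)$, $F'=F(\gamma)$ and $N=[F':F]$. Put $B=E(\gamma^N)=\mathbb Q(2^{N/n})\subset F$. Write $\alpha=\sum_{0\le i<N}b_i\gamma^i$ with $b_i\in B$. These terms are the components $\alpha_\chi$.

The field $\mathbb Q(2^{1/n})$ has a single place above $2$. With ${\rm ord}(2)=1$, the value group of $B$ is $\frac Nn\mathbb Z$, and ${\rm ord}(\gamma^i)=in'/n$. Since $n'$ is odd and $N$ is a power of $2$, the nonzero terms have distinct valuations. Thus $|\alpha_\chi|_v\le|\alpha|_v=|\sigma\alpha|_v$ for all $\chi$, all $\sigma$ and all $v\mid2$. By (1), $\delta(\alpha)\le0$, and Proposition 3.3 applies.

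We have shown that $T\subset\mathcal G_\alpha$, so $\alpha$ is a common eigenvector of $T$. Put $\pi=2^{1/n}$, and let $N'\mid n$ be its degree over $\mathbb Q(\mu)$. The real field $\mathbb Q(\pi^{N'})$ is abelian over $\mathbb Q$, so $\pi^{N'}\in\{2,\sqrt2\}$. Hence
$$\alpha=\sum_{0\le i<N'}b_i\pi^i\qquad\text{with }b_i\in\mathbb Q(\sqrt2).$$
The group $T$ acts on these $\pi^i$ by distinct characters. So only one term is nonzero, say $\alpha=b\pi^i$.

Let $b'$ be the conjugate of $b$ in $\mathbb Q(\sqrt2)$. Then $h(b'/b)\le2h(\alpha)<1/5$. The least positive height of a number of degree at most $2$ is $\frac12\log\frac{1+\sqrt5}2>0.24$. Therefore $b'=\pm b$, and $\alpha=2^xy$ with $x\in\mathbb Q$ and $y\in\mathbb Q^\times$.

If an odd prime divided the numerator or denominator of $y$, we would have $h(\alpha)\ge\log3$. So $\alpha$ is a rational power of $2$, up to sign. ∎
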